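\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exa}[thm]{Example}
\newenvironment{pff}{\noindent{\em Proof:}}{\hfill$\Box$\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\ld}{\lambda}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}\textbf{Torsion-Free Cohomology and Brauer Groups\\ of Generalized Kummer Varieties}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
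\end{center}

\bigskip

\begin{abstract}
Kapfer and Menet proved that the generalized Kummer fourfold has torsion-free integral cohomology, and asked about higher dimensions. Hartlieb and Verni asked whether the topological Brauer group of a generalized Kummer variety always vanishes.

Let $K_n$ be the generalized Kummer variety of dimension $2n-2$. For every $n$ and every prime $p$ we find the exact degree up to which $H^*(K_n;\Z)$ is free of $p$-torsion. There is no $p$-torsion at all if $p\nmid n$ or $p=n$. If $p$ is a proper divisor of $n$, there is none below degree $2n-2n/p+2$, and this bound is attained. Thus the cohomology is torsion-free exactly when $n$ is prime, and the topological Brauer group vanishes for all $n$. The proof includes a study of Fock lattices, one prime at a time, resembling the one that Bessenrodt and Hill applied to Cartan matrices of symmetric groups.
\end{abstract}

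\section{Introduction}

Beauville \cite{be} constructed two infinite series of compact hyperk\"ahler manifolds: the Hilbert schemes of points on a K3 surface, and the generalized Kummer varieties. If $A$ is an abelian surface, the generalized Kummer variety $K_n$ is the fibre over $0$ of the summation map from the Hilbert scheme $A^{[n]}$ to $A$. It has dimension $2n-2$, and is also written $\mathrm{Kum}_{n-1}(A)$. Its rational cohomology was computed by G\"ottsche and Soergel \cite{gs}. Markman \cite{ma} proved that the Hilbert schemes of K3 and abelian surfaces have torsion-free cohomology, and Totaro \cite{to} extended this to all projective surfaces with torsion-free cohomology.

Less is known for $K_n$. Kapfer and Menet \cite{km} proved that $H^*(K_3;\Z)$ is torsion-free, and raised the question for larger $n$ in their erratum. Hartlieb and Verni \cite{hv} studied the topological Brauer group $\Tors H^3(K_n;\Z)$. They showed that it is killed by $\gcd(8,n)$ if $n\neq6$ and by $6$ if $n=6$, and asked whether it vanishes for even $n$ \cite[Question 1.4]{hv}. Recently Fu, Huang and Li \cite[Theorem A.1]{fhl} proved that $H^*(K_n;\Z)$ has no $p$-torsion for $p>n$, and recorded the general problem as open for $n\geq4$. Zou \cite[Appendix A]{z} has related results for crystalline cohomology.

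We determine the torsion-free range for every $n$ and $p$ (Theorem~\ref{main}). If $p\nmid n$ or $p=n$, then $H^*(K_n;\Z)$ has no $p$-torsion. If $p$ is a proper divisor of $n$, then $H^j(K_n;\Z)$ has no $p$-torsion for
\[
j\leq 2n-2n/p+1,
\]
and it does have $p$-torsion in the next degree. In particular, the theorem of Kapfer and Menet holds for all prime $n$ and for no composite $n$, and the topological Brauer group is always zero. We also find the exact degree up to which all integral classes on $K_n$ extend to $A^{[n]}$ (Theorem~\ref{restriction}). We do not compute the nonzero torsion groups.

The Fock lattice viewpoint is suggested by the paper of Bessenrodt and Hill \cite{bh} on Cartan invariants of symmetric groups, which builds on \cite{bk,hi}. There, an operator on a tensor power of the ring of symmetric functions is transparent on power sums, so its arithmetic lies entirely in the position of the integral lattice. The lattice is examined one prime at a time, the contributions are sorted by class regular partitions, and determinants are compared by counting parts. Our setting is analogous, with the homology of the $A^{[n]}$ as the lattice and the classes of $H^1(A)$ as the operators. In two places a comparison of determinants identifies a lattice outright. The first (Proposition~\ref{basis}) adapts an argument of Qin and Wang \cite{qw} to a surface with odd cohomology. The second (Proposition~\ref{end}) is a version over $\Z$, for $A$, of a theorem of Braden and Mautner \cite{bm} on the plane. Our use of intersection numbers along strata is modelled on \cite{dm,jmw}.

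The results are stated in section~\ref{results}, and the lattice is described in section~\ref{lattice}. Sections~\ref{principal} and~\ref{determinant} prove torsion-freeness, and section~\ref{sharp} shows that the range cannot be improved.

\section{Background and preliminaries}

\subsection{Partitions and Characters}
Let $\Par(n)$ be the set of partitions of $n$. We write $l(\ld)$ for the number of parts of $\ld$, and $a_m(\ld)$ for the multiplicity of the part $m$. A partition is \emph{$p$-class regular} if none of its parts is divisible by $p$. We need the classical identity
\begin{equation}\label{parts}
\prod_{\ld\in\Par(n)}\prod_i\ld_i=\prod_{\ld\in\Par(n)}\prod_m a_m(\ld)!\,.
\end{equation}
Indeed, on each side the factor $r$ is written down $\sum_{j\geq1}|\Par(n-jr)|$ times.

Let $R(\mathfrak S_n)$ be the character ring of the symmetric group, viewed as a ring of functions on $\Par(n)$. For a composition $\alpha$ of $n$, let $\pi_\alpha$ be the permutation character on the cosets of the Young subgroup. Thus $\pi_\alpha(\ld)$ counts the ways of distributing the parts of $\ld$ into groups with sums $\alpha_1,\alpha_2,\ldots$. The $\pi_\mu$, $\mu\in\Par(n)$, form a basis of $R(\mathfrak S_n)$. The matrix $(\pi_\mu(\ld))$ is triangular, with diagonal entries $\prod_m a_m(\ld)!$.

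Let $\Lambda$ be the ring of symmetric functions, with power sums $\mathsf p_m$ and complete symmetric functions $\mathsf h_m$. It is the polynomial ring on the $\mathsf h_m$, and $\sum_m\mathsf h_mt^m=\exp(\sum_m\mathsf p_mt^m/m)$.

\subsection{Hilbert Schemes and Kummer Varieties}
Write $A=V/\Gamma$. Let $v_1,\ldots,v_4$ be an oriented basis of $\Gamma$, and $e_1,\ldots,e_4$ the dual basis of $H^1(A;\Z)$. Put $M_n=A^{[n]}$. Let $\rho:M_n\to A^{(n)}$ be the Hilbert--Chow morphism and $\sigma:M_n\to A$ the summation map, so that $K_n=\sigma^{-1}(0)$. The topology of these spaces does not depend on the complex structure of the torus. We therefore assume that $A=E\times E'$, where the elliptic curve $E$ is spanned by $v_1,v_2$ and $E'$ by $v_3,v_4$.

The groups $H^*(M_n;\Z)$ are torsion-free \cite{ma,to}. The symmetric product $A^{(n)}$ is stratified by partitions. Over a point of the stratum $\ld$, the fibre of $\rho$ is $F_\ld=\prod_iP_{\ld_i}$, where the punctual Hilbert scheme $P_m$ is irreducible of dimension $m-1$ \cite{br}. If $Y_\ld$ is the preimage of the stratum, then by \cite{es}
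\begin{equation}\label{ES}
Y_\ld\cdot F_\ld=\prod_i(-1)^{\ld_i-1}\ld_i .
\end{equation}

The map $K_n\times V\to M_n$, $(\xi,v)\mapsto\xi+v/n$, is a covering with group $\Gamma$. Its cellular chain complex $C_n$ is a bounded complex of finitely generated free $\Z[\Gamma]$-modules, and
\[
H_*(C_n)=H_*(K_n;\Z),\qquad H_*(C_n\otimes_{\Z[\Gamma]}\Z)=H_*(M_n;\Z).
\]
Here $\Gamma$ acts on $K_n$ by translations, through $\Gamma/n\Gamma\cong A[n]$. The finite covering $K_n\times A\to M_n$ shows that $H_*(K_n;\Q)^\Gamma$ injects into $H_*(M_n;\Q)$.

For $\ld\in\Par(n)$ let $A_\ld=\{c\in A^{l(\ld)}\mid\sum\ld_ic_i=0\}$. The decomposition theorem for $\rho$ gives an $A[n]$-equivariant isomorphism \cite{gs}
\[
H_j(K_n;\Q)\cong\bigoplus_{\ld\in\Par(n)}H_{j-2n+2l(\ld)}(A_\ld;\Q)^{\prod_m\mathfrak S_{a_m(\ld)}}.
\]

\begin{lem}\label{rational}
Let $\chi$ be a character of $A[n]$ of order $d$. The $\chi$-isotypic part of $H_j(K_n;\C)$ is zero for $j<2n-2n/d$ and for $j=2n-2n/d+1$. It is one-dimensional for $j=2n-2n/d$. If $d=n$, it is zero in all other degrees.
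\end{lem}

\begin{pff}
The group $A_\ld$ has component group $A[\gcd\ld]$, and $A[n]$ acts on its homology through this quotient. So $\ld$ contributes only if $d$ divides all its parts. Such a $\ld$ has $l(\ld)<n/d$, unless $\ld=(d^{n/d})$. In that case $H_0(A_\ld)$ is the regular representation of $A[d]$, and $H_1(A_\ld)$ has no $\mathfrak S_{n/d}$-invariants. If $d=n$, then $A_\ld$ is finite.
\end{pff}

\subsection{The Fock Space}
We identify homology with cohomology on $A$ and on $M_n$ by Poincar\'e duality. Put
\[
\F=\bigoplus_{n\geq0}\F_n,\qquad\F_n=H_*(M_n;\Z).
\]
We call $n$ the \emph{weight}, and we grade $\F$ by \emph{homological} degree. By the theorem of Nakajima and Grojnowski \cite{na,gr}, $\F\otimes\Q$ is the free graded-commutative algebra on classes $q_m(\alpha)$, where $m\geq1$ and $\alpha$ runs over a basis of $H^*(A;\Q)$. If $\alpha\in H^i(A)$, then $q_m(\alpha)$ has weight $m$ and degree $2m+2-i$. The monomial $q_{m_1}(\alpha_1)\cdots q_{m_l}(\alpha_l)$ is the image of $\alpha_1\times\cdots\times\alpha_l$ under the correspondence given by the closure of
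\begin{equation}\label{corr}
\{(c,\xi)\in A^l\times M_n\mid c_1,\ldots,c_l\mbox{ distinct},\ \rho(\xi)=\textstyle\sum m_ic_i\}.
\end{equation}
The intersection number of two monomials is the signed sum, over all matchings of their factors, of the products of the numbers
\begin{equation}\label{wick}
\la q_m(\alpha),q_{m'}(\alpha')\ra=\delta_{mm'}(-1)^{m-1}m\int_A\alpha\alpha'.
\end{equation}
We use three results of Qin and Wang \cite[Lemma 3.2, Proposition 3.5, Lemma 3.6, \S4.1]{qw}, valid for any smooth projective surface. The third rests on \cite[Chapter 9]{na}.
\begin{itemize}
\item[(Q1)] $\F$ is a subring of $\F\otimes\Q$, and contains $q_m(\alpha)$ for integral $\alpha$.
\item[(Q2)] $q_m(1)^a/(m^aa!)\in\F$ for all $m$ and $a$.
\item[(Q3)] If $C$ is a smooth irreducible curve, then $\mathsf p_m\mapsto q_m([C])$ maps $\Lambda$ into $\F$.
\end{itemize}

Let $\theta_i$ be multiplication by $\sigma^*e_i$ on $\F$. Let $\varepsilon_i$ be the operator that sweeps a cycle by the circle of translations in the direction $v_i$. On \eqref{corr} we have $\sigma(\xi)=\sum m_ic_i$, and \eqref{corr} is translation invariant. Hence, with suitable orientations, both operators are odd derivations, and
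\begin{equation}\label{theta}
\theta_i\,q_m(\alpha)=m\,q_m(e_i\alpha),\qquad\varepsilon_i\,q_m(\alpha)=q_m(\iota_{v_i}\alpha),
\end{equation}
where $\iota$ denotes contraction.

\subsection{Correspondences}\label{correspondences}
Let $f:X\to B$ and $f':X'\to B$ be morphisms of complex varieties, with $X$ and $X'$ smooth and projective. There are isomorphisms
\[
H_r^{BM}(X\times_BX';\Z)\cong\Hom_{D(B)}(Rf_*\Z,Rf'_*\Z[2\dim X'-r])
\]
which turn convolution into composition; see \cite[\S8.6]{cg} and \cite[\S3]{jmw}. Suppose that $B=A$ and that $f,f'$ are fibre bundles. Then these complexes have locally constant cohomology, so they may be regarded as complexes of $\Z[\Gamma]$-modules. A correspondence over $A$ therefore acts $\Gamma$-equivariantly on the cohomology of the fibres, and dually on the chain complexes of the $\Gamma$-coverings.

For example, multiplication by $q_m(e_1e_2e_3e_4)$ is Nakajima's correspondence that adds a subscheme of length $m$ at the origin. It preserves $\sigma$. So it is induced by a morphism $C_a[2m-2]\to C_{a+m}$ in the derived category of $\Z[\Gamma]$-modules.

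\section{The Torsion-Free Range}\label{results}

\begin{thm}\label{main}
Let $n\geq2$ and let $p$ be a prime.
\begin{itemize}
\item[(a)] If $p\nmid n$ or $p=n$, then $H^*(K_n;\Z)$ has no $p$-torsion.
\item[(b)] If $p$ is a proper divisor of $n$, then $H^j(K_n;\Z)$ has no $p$-torsion outside the range
\[
2n-2n/p+2\leq j\leq2n+2n/p-5 .
\]
\item[(c)] In case (b), there is $p$-torsion at both ends of this range.
\end{itemize}
\end{thm}

The two ends are exchanged by the duality
\begin{equation}\label{duality}
\Tors H^j(K_n;\Z)\cong\Tors H_{j-1}(K_n;\Z)\cong\Tors H^{4n-3-j}(K_n;\Z),
\end{equation}
so only the lower one will concern us.

\begin{thm}\label{restriction}
Let $\ell$ be the smallest prime divisor of $n$. The restriction map $H^j(A^{[n]};\Z)\to H^j(K_n;\Z)$ is surjective for $j<2n-2n/\ell$. It is not surjective for $j=2n-2n/\ell$.
\end{thm}

A composite $n$ satisfies $n\geq4$, and $2n-2n/p\geq n$ for every $p$. Theorem~\ref{main} thus has the following consequence.

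\begin{cor}\label{brauer}
Let $X$ be a hyperk\"ahler manifold deformation equivalent to $K_n$. Then $H^*(X;\Z)$ is torsion-free if and only if $n$ is prime. For every $n$, the group $H^j(X;\Z)$ is torsion-free when $j\leq\max(5,n+1)$. In particular, the topological Brauer group of $X$ vanishes. If $X$ is projective of Picard number $\varrho$, then $\mathrm{Br}(X)\cong(\Q/\Z)^{b_2(X)-\varrho}$.
\end{cor}

The last assertion follows from the standard exact sequence
\[
0\to(\Q/\Z)^{b_2(X)-\varrho}\to\mathrm{Br}(X)\to\Tors H^3(X;\Z)\to0 .
\]

\begin{exa}
Let $n=2p$. Then $p$-torsion occurs in the degrees $4p-2$ and $4p-1$, and nowhere else. For the sixfold $K_4$, all groups other than $H^6$ and $H^7$ are torsion-free.
\end{exa}

\begin{exa}
The table covers the composite $n\leq10$. For $n=2,3,5,7$ there is no torsion.
\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
$n$&$\dim K_n$&Primes&First and last degree with torsion\\ \hline
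4&6&2&6, 7\\
6&10&2; 3&8, 13; \ 10, 11\\
8&14&2&10, 19\\
9&16&3&14, 19\\
10&18&2; 5&12, 25; \ 18, 19\\ \hline
\end{tabular}
\end{center}
\end{exa}

We now fix $p$ and split the problem. Let $n'$ be the largest divisor of $n$ prime to $p$, and let $\Oc$ be the ring obtained from $\Z_p$ by adjoining the $n'$-th roots of unity. The action of $A[n']$ gives
\[
H^*(K_n;\Oc)=\bigoplus_\chi H^*(K_n;\Oc)_\chi,
\]
where $\chi$ runs over the characters of $A[n']$. The summand for $\chi=1$ is defined over $\Z_p$. We call it the \emph{principal part}, and mark it with a superscript $\circ$, in homology as well. If $R$ is the localization of $\Z_p[\Gamma]$ at the kernel of the augmentation to $\Z/p$, then
\[
H_*(K_n;\Z_p)^\circ=H_*(C_n\otimes_{\Z[\Gamma]}R).
\]
We will read off the principal part from the action of the $\theta_i$ on $\F$, and reduce the other summands to smaller $n$.

\section{The Lattice}\label{lattice}

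For $m\geq1$ and increasing indices $i<j<k$, define
\begin{gather*}
x_m=q_m(e_1e_2e_3e_4),\qquad y_m^{ijk}=q_m(e_ie_je_k),\\
w_m^{ij}=\tfrac1mq_m(e_ie_j),\qquad u_m^i=\tfrac1mq_m(e_i),\qquad z_m=\tfrac1mq_m(1).
\end{gather*}
Their degrees are $2m-2$, $2m-1$, $2m$, $2m+1$ and $2m+2$. Write $z_m^{[a]}=z_m^a/a!$. Let $h_m^{ij}$ be the image of $\mathsf h_m$ under $\mathsf p_r\mapsto q_r(e_ie_j)$.

\begin{prp}\label{basis}
The ring $\F$ is the tensor product of the polynomial ring on the $x_m$ and $h_m^{ij}$, the exterior algebra on the $y_m^{ijk}$ and $u_m^i$, and the divided power algebra on the $z_m$.
\end{prp}

\begin{pff}
Let $L\subset\F\otimes\Q$ be this tensor product. We first show that $L\subset\F$. The elements $x_m$, $y_m^{ijk}$ and $z_m^{[a]}$ lie in $\F$ by (Q1) and (Q2).

Given $i<j$, there is a complex structure on $V$, with the given orientation, for which $A$ is a product of two elliptic curves, one of them of class $e_ie_j$. Such complex structures form part of the connected space $\mathrm{GL}_4^+(\mathbb R)/\mathrm{GL}_2(\C)$. Along a path in this space the Douady spaces form a smooth proper family, and the classes defined by \eqref{corr} are locally constant. Hence $h_m^{ij}\in\F$ by (Q3).

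Put $H(t)=\sum_mh_m^{ij}t^m=\exp(\sum_mw_m^{ij}t^m)$. By \eqref{theta},
\[
H(t)^{-1}\varepsilon_iH(t)=\sum_mu_m^jt^m,\qquad H(t)^{-1}\varepsilon_jH(t)=-\sum_mu_m^it^m .
\]
So the $u_m^i$ lie in $\F$, and $L\subset\F$.

The lattices $L_n\subset\F_n$ have the same rank. It therefore suffices to show that the intersection form on $L_n$ has determinant $\pm1$. By \eqref{wick}, this form is a tensor product of forms indexed by the pairs of complementary monomials in the $e_i$. We have $\la x_m^a,z_m^{[a]}\ra=\pm1$, and $\la y_m^{ijk},u_m^l\ra=\pm1$ for the remaining index $l$. So the factors belonging to these pairs are unimodular. A pair $e_ie_j$, $e_ke_l$ contributes $\Lambda\otimes\Lambda$. The two copies of $\Lambda$ are isotropic, and are paired by the Hall form composed with $\mathsf p_m\mapsto(-1)^{m-1}s\,\mathsf p_m$, where $s=\pm1$ is fixed. This substitution is an automorphism of $\Lambda$, and the Hall form is unimodular.
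\end{pff}

Next we pass to the power sums. Let $S_m\subset\F\otimes\Q$ be the ring generated by $x_m$, $y_m^{ijk}$, $w_m^{ij}$, $u_m^i$ and the $z_m^{[a]}$. Let $S_m^a$ be its part of weight $ma$. By \eqref{theta}, it is stable under the $\theta_i$. For a partition $\ld$ put
\[
S_\ld=\bigotimes_mS_m^{a_m(\ld)}.
\]

\begin{cor}\label{filtration}
The lattice $\F_n$ has a filtration, stable under the $\theta_i$, whose associated graded module is $\bigoplus_{\ld\in\Par(n)}S_\ld$.
\end{cor}

\begin{pff}
Intersect $\F_n$ with the span of the monomials in the $q_m(\alpha)$ that have at least $l$ factors, for $l=1,2,\ldots$. These spans are stable by \eqref{theta}. Now $h_m^{ij}$ equals $w_m^{ij}$ plus monomials with more factors. So the leading terms of the monomial basis in Proposition~\ref{basis} form the monomial basis of $\bigoplus_\ld S_\ld$.
\end{pff}

\section{The Principal Part}\label{principal}

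\subsection{Modules over an Exterior Algebra}
Put $k=\Z/p$. Let $\Theta=H^*(A;k)$ be the exterior algebra on $\theta_1,\ldots,\theta_4$, each of degree $-1$. Modules are graded and finite dimensional, and the $\theta_i$ act on tensor products as derivations. The algebra $\Theta$ is local and self-injective, so free, projective and injective modules coincide. The tensor product of a free module with any module is free. The socle of a free module of rank one is its part of lowest degree.

For a module $X$ with injective hull $I(X)$, we define two numbers, both infinite if $X$ is free.
\begin{itemize}
\item $f(X)$ is the largest $d$ such that $X$ is the direct sum of a free module and a module in degrees $\geq d$. Equivalently, it is the lowest degree of $\soc X/\theta_1\theta_2\theta_3\theta_4X$.
\item $g(X)$ is the largest $d$ such that $I(X)/X$ lies in degrees $\geq d+1$. Equivalently, $g(X)+1$ is the lowest degree of $\mathrm{Ext}^1_\Theta(k,X)=\soc(I(X)/X)$.
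\end{itemize}

\begin{lem}\label{fg}
\begin{itemize}
\item[(a)] $g(X)\geq f(X)$.
\item[(b)] If $Y$ is an extension of $X$ and $X'$, then $f(Y)\geq\min(f(X),f(X'))$ and $g(Y)\geq\min(g(X),g(X'))$.
\item[(c)] $f(X\otimes Y)\geq f(X)+f(Y)$ and $g(X\otimes Y)\geq g(X)+f(Y)$.
\item[(d)] If $0\to X\to G\to Y\to0$ is exact with $G$ free, then $f(Y)\geq f(X)+1$.
\end{itemize}
\end{lem}

\begin{pff}
If $X$ lies in degrees $\geq d$, so does $I(X)$. The two have the same socle, so they agree in degree $d$. This gives (a). For (b), the free summands of $X$ and $X'$ split off from $Y$, and $\mathrm{Ext}^1$ is half exact. The first inequality in (c) is clear. For the second, discard the free summand of $Y$ and filter the rest by copies of $k$ in degrees $\geq f(Y)$. In (d), $Y$ is the sum of $I(X)/X$ and a free module, so (a) applies.
\end{pff}

\subsection{The Estimate}
From now on in this section, a bar denotes reduction modulo $p$.

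\begin{lem}\label{one}
Let $p\nmid m$ and $a\geq1$.
\begin{itemize}
\item[(a)] If $p\nmid a$, then $\bar S_m^a$ is free.
\item[(b)] $f(\bar S_m^a)\geq2ma-6$ and $g(\bar S_m^a)\geq2ma-3$.
\item[(c)] $f(\bar S_m^p)\geq2mp-2$.
\end{itemize}
\end{lem}

\begin{pff}
Rescaling the generators by powers of $m$ identifies $\bar S_m^a$ with $\bar S_1^a$, shifted up by $(2m-2)a$. So we may take $m=1$.

(a) The $\varepsilon_j$ act on $\bar S_1^a$, and $\theta_i\varepsilon_j+\varepsilon_j\theta_i=a\delta_{ij}$. Thus every element $s$ of the socle satisfies $\theta_1\theta_2\theta_3\theta_4\varepsilon_4\varepsilon_3\varepsilon_2\varepsilon_1s=a^4s$.

(b) Let $T=\bigoplus_rT^r$ be the subalgebra of $\bar S_1$ generated by $x_1$ and the four $y_1^{ijk}$, graded by weight. It is $\Theta$-stable. For $r\geq4$, the module $T^r$ is free of rank one. For $r\leq3$, multiplication by $x_1^{4-r}$ identifies $T^r$ with the part of $T^4$ in degrees $\leq r$. Hence $f(T^r)\geq0$ and $g(T^r)\geq r$.

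Now $\bar S_1$ is a free $T$-module on the monomials $\mu$ in the $w_1^{ij}$, $u_1^i$ and $z_1^{[c]}$. The element $\theta_i\mu$ is a $T$-linear combination of such monomials of smaller degree. Filtering by the degree of $\mu$, we see that $\bar S_1^a$ is an iterated extension of modules $T^r\mu$, with $\mu$ of weight $a-r$. The degree of $\mu$ is at least $2(a-r)$. Only $r\leq3$ matters, and Lemma~\ref{fg}(b) gives both bounds.

(c) Let $H=\bar S_1^1$. Let $\Sym H$ be polynomial on the even basis elements of $H$ and exterior on the odd ones. Let $D$ be the exterior algebra on the even ones, tensored with the divided power algebra on the odd ones. The Koszul resolution of $k$ over $\Sym H$ has, in weight $p$, the form
\[
0\to D^p\to\Sym^1H\otimes D^{p-1}\to\cdots\to\Sym^{p-1}H\otimes D^1\to\Sym^pH\to0 .
\]
It is an exact sequence of $\Theta$-modules, the $\theta_i$ acting as derivations. For $0<i<p$ we have $\Sym^iH=\bar S_1^i$, so the $p-1$ middle terms are free by (a). The module $D^p$ lies in degrees $\geq p-1$, because $x_1$ is the only generator of degree $0$ and is exterior in $D$. Applying Lemma~\ref{fg}(d) $p-1$ times gives $f(\Sym^pH)\geq2p-2$.

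Finally, $\Sym^pH\to\bar S_1^p$ is bijective in degrees below $4p$. The condition $f\geq2p-2$ involves only degrees up to $2p+1$.
\end{pff}

Suppose that $n=pb$. Since $\theta_ix_p=0$, the $\theta_i$ act on
\[
\F_n'=\F_n/x_p^{b-1}\F_p ,
\]
and this group is torsion-free by Proposition~\ref{basis}.

\begin{prp}\label{estimate}
If $p\nmid n$, then $\bar\F_n$ is free. If $n=pb$ and $N=2n-2b$, then
\[
g(\bar\F_n)\geq N\qquad\mbox{and}\qquad g(\bar\F_n')\geq N+1 .
\]
\end{prp}

\begin{pff}
We use Corollary~\ref{filtration}. If $p\nmid m\,a_m(\ld)$ for some $m$, then $\bar S_\ld$ is free by Lemma~\ref{one}(a). This proves the first statement. For the others, we may assume that each factor $\bar S_m^a$ of $\bar S_\ld$ has $ma=pc$ for an integer $c\geq1$. Give this factor the \emph{share} $s=2ma-2c$. The shares add up to $N$. There are three cases.
\begin{itemize}
\item[(i)] $p\mid m$. The factor lies in degrees $\geq2ma-2a$. So $f\geq s$, and $f\geq s+2$ if $m>p$.
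\item[(ii)] $p\nmid m$ and $a=p$. Then $c=m$. By Lemma~\ref{one}(c), $f\geq s$, and $f\geq s+2$ if $m>1$.
\item[(iii)] $p\nmid m$ and $a\geq2p$. Then $c\geq2$. By Lemma~\ref{one}(b), $g\geq s+1$. Also $f\geq s$ unless $c=2$, that is, unless $m=1$ and $a=2p$.
\end{itemize}
Thus every factor except $\bar S_1^{2p}$ has $f\geq s$, and every factor except $\bar S_p^a$ and $\bar S_1^p$ has $g\geq s+1$.

Suppose that $\ld$ is neither $(p^b)$ nor $(p^{b-1},1^p)$. Then some factor has $g\geq s+1$, and we choose $\bar S_1^{2p}$ if it occurs. Use $g$ for this factor and $f$ for the others in Lemma~\ref{fg}(c). The result is $g(\bar S_\ld)\geq N+1$. The two excluded partitions have $f(\bar S_\ld)\geq N$. Hence $g(\bar\F_n)\geq N$.

The subgroup $x_p^{b-1}\F_p$ is spanned by part of the monomial basis. So $\bar\F_n'$ has a filtration with the same pieces, except for $\ld=(p^{b-1})\cup\mu$ with $\mu\in\Par(p)$. For $\mu=(p)$, the piece becomes $\bar S_p^b/x_p^{b-1}\bar S_p^1$, which lies in degrees $\geq N+1$. Otherwise it becomes
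\[
(\bar S_p^{b-1}/kx_p^{b-1})\otimes\bar S_\mu .
\]
This is free unless $\mu=(1^p)$, and then it has $f\geq(b-1)(2p-2)+1+(2p-2)=N+1$.
\end{pff}

\subsection{From the Hilbert Scheme to the Fibre}
The following lemma is a form of the Leray--Hirsch theorem. For a complex $C$ of $R$-modules, $\Theta=H^*(\Gamma;k)$ acts naturally on $H_*(C\otimes^L_Rk)$ by cap product. For $C=C_n\otimes R$ this is the action on $\bar\F_n$ considered above.

\begin{lem}\label{comparison}
Let $C$ be a bounded complex of finitely generated free $R$-modules, and assume that $H=H_*(C\otimes_R\Z_p)$ is torsion-free. Let $j<g(\bar H)$. Then $H_j(C)\to H_j$ is a split injection of $\Z_p$-modules. In particular, $H_j(C)$ is torsion-free and $\Gamma$ acts trivially on it.
\end{lem}

\begin{pff}
Choose homogeneous linear forms on $H$, of degrees $j_1,\ldots,j_r$, that reduce to a basis of the dual of $\soc\bar H$. Since $H$ is torsion-free, they define a morphism
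\[
\phi:C\to G=\bigoplus_i\Z_p[j_i]
\]
in the derived category of $R$-modules, factoring through $C\otimes_R\Z_p$. The module $H_*(G\otimes^L_Rk)=\bigoplus_iH_*(A;k)[j_i]$ is free over $\Theta$. The map from $\bar H$ to it is $\Theta$-linear and bijective on socles, so it is an injective hull.

Therefore $\mathrm{Cone}(\phi)\otimes^L_Rk$ has homology $I(\bar H)/\bar H$, which lies in degrees greater than $g(\bar H)$. By Nakayama's lemma, the homology of $\mathrm{Cone}(\phi)$ also lies in these degrees. So $H_j(C)\to H_j(G)$ is bijective for $j<g(\bar H)$, and it factors through $H_j$.
\end{pff}

\begin{prp}\label{princ}
If $p\nmid n$ or $p=n$, then $H_*(K_n;\Z_p)^\circ$ is torsion-free. If $p\mid n$, then $H_j(K_n;\Z_p)^\circ$ is torsion-free for $j\leq2n-2n/p$.
\end{prp}

\begin{pff}
The case $p\nmid n$ is immediate from Proposition~\ref{estimate} and Lemma~\ref{comparison}. For $n=p$, the principal part is the whole homology, and the same two results show that it is torsion-free in degrees below $2p-2$. As $K_p$ has real dimension $4p-4$, the remaining degrees follow from \eqref{duality}.

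Now let $n=pb$ with $b\geq2$. Put $N=2n-2b$ and $t=(b-1)(2p-2)$. By section~\ref{correspondences}, multiplication by $x_p^{b-1}$ is induced by a morphism $C_p[t]\to C_n$. Let $C$ be its cone, tensored with $R$. Then $H_*(C\otimes_R\Z_p)=\F_n'\otimes\Z_p$. By Proposition~\ref{estimate} and Lemma~\ref{comparison}, $H_j(C)$ is torsion-free with trivial $\Gamma$-action for $j\leq N$. Consider the exact sequence
\[
H_{j-t}(K_p;\Z_p)\stackrel{\psi}{\longrightarrow}H_j(K_n;\Z_p)^\circ\longrightarrow H_j(C).
\]
Its outer terms are torsion-free for $j\leq N$. So it is enough to show that $\psi$ is injective after extending scalars to $\overline{\Q}_p$.

We check this on each $\Gamma$-isotypic part. On invariants, $\psi$ is a restriction of the injective map $x_p^{b-1}:\F_p\to\F_n$, with scalars extended. Let $\chi$ have order $p$. By Lemma~\ref{rational}, the $\chi$-part of the source is zero unless $j=N$, and for $j=N$ the $\chi$-parts of the source and target are both one-dimensional. The $\chi$-part of $H_N(C)$ is zero. So $\psi$ is surjective on $\chi$-parts, and hence injective.
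\end{pff}

\section{The Determinant}\label{determinant}

It remains to treat the characters $\chi\neq1$. We use the ring
\[
\mathcal R_n=H_{4n}^{BM}(M_n\times_{A^{(n)}}M_n;\Z)=\mathrm{End}(R\rho_*\Z).
\]
The part of the fibre product over the stratum $\ld$ is irreducible of dimension $2n$. Let $Z_\ld$ be its closure. The classes $[Z_\ld]$ form a basis of $\mathcal R_n$. An element $\varphi\in\mathcal R_n$ acts on the stalk $H^{2n-2l(\ld)}(F_\ld;\Z)\cong\Z$ by an integer $\varphi(\ld)$. This defines a ring homomorphism from $\mathcal R_n$ to the functions on $\Par(n)$.

\begin{prp}\label{end}
This homomorphism maps $\mathcal R_n$ isomorphically onto $R(\mathfrak S_n)$. The element corresponding to $\pi_\alpha$ factors through $R\rho_{\alpha*}\Z$, where $\rho_\alpha:\prod_iM_{\alpha_i}\to A^{(n)}$ is the natural map.
\end{prp}

\begin{pff}
We have $[Z_\ld](\mu)=0$ unless the stratum $\mu$ lies in the closure of the stratum $\ld$. Near a point of the stratum $\ld$, the correspondence $Z_\ld$ evaluates a class of degree $2n-2l(\ld)$ on $F_\ld$, and returns that multiple of $[Y_\ld]$. So $[Z_\ld](\ld)=\pm\prod_i\ld_i$ by \eqref{ES}. Hence the homomorphism is injective, and the index of its image in $\Z^{\Par(n)}$ is the left side of \eqref{parts}.

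Let $G_\alpha\subset(\prod_iM_{\alpha_i})\times_{A^{(n)}}M_n$ be the closure of the graph of the disjoint union map. Let $c$ be a point of the stratum $\ld$. The fibre $\rho_\alpha^{-1}(c)$ has one connected component for each way of writing $c$ as a sum of effective cycles of degrees $\alpha_1,\alpha_2,\ldots$. This component has dimension $n-l(\ld)$ if the cycles have disjoint supports, and smaller dimension otherwise. There are $\pi_\alpha(\ld)$ components of the first kind. Near each of them, $G_\alpha$ is the graph of an isomorphism onto a neighbourhood of $\rho^{-1}(c)$. It follows that the composite of $G_\alpha$ with its transpose takes the value $\pi_\alpha(\ld)$ at $\ld$.

So the image contains $R(\mathfrak S_n)$. The index of $R(\mathfrak S_n)$ in $\Z^{\Par(n)}$ is the right side of \eqref{parts}. The two lattices are therefore equal.
\end{pff}

The values of a character at a permutation and at its $p'$-part are congruent modulo $p$. Moreover, $\Oc^{\Par(n)}$ is integral over $\mathcal R_n\otimes\Oc$. Hence every maximal ideal of $\mathcal R_n\otimes\Oc$ has the form
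\[
\{\varphi\mid\varphi(\ld)\in p\Oc\},\qquad\ld\mbox{ a $p$-class regular partition of }n.
\]

\begin{prp}\label{descent}
Let $\chi$ be a character of $A[n']$ of order $d>1$, and put $r=n/d$. If $H^{j-2n+2r}(K_r;\Z_p)$ is torsion-free, then so is $H^j(K_n;\Oc)_\chi$.
\end{prp}

\begin{pff}
By section~\ref{correspondences}, $\mathcal R_n\otimes\Oc$ acts on the torsion submodule $U$ of $H^j(K_n;\Oc)_\chi$. For each $p$-class regular $\ld$ we find an element $\varphi$ with $\varphi U=0$ and $p\nmid\varphi(\ld)$. Then the annihilator of $U$ lies in no maximal ideal, and $U=0$.

Suppose first that $\ld=d\mu$ for some $\mu\in\Par(r)$. Map $M_r$ to $A^{(n)}$ by $\xi\mapsto d\rho(\xi)$. Let $W\subset M_r\times_{A^{(n)}}M_n$ be the closure of the part over the stratum $\ld$. It has dimension $r+n$, so the composite $\varphi$ of $W$ with its transpose lies in $\mathcal R_n$. Two applications of \eqref{ES}, as in the previous proof, give
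\[
\varphi(\ld)=\pm\prod_i\ld_i\mu_i,
\]
which is prime to $p$. The action of $\varphi$ on $H^j(K_n;\Oc)$ factors through the cohomology, in degree $j-2n+2r$, of a fibre of $d\sigma:M_r\to A$. This fibre consists of $d^4$ copies of $K_r$. So $\varphi U=0$.

Now suppose that $\ld$ has a part not divisible by $d$. Put $a_m=a_m(\ld)$. We have
\[
\sum_a\pi_{(a,n-a)}(\ld)\,t^a=\prod_m(1+t^m)^{a_m}.
\]
Modulo $p$, the lowest nonconstant term of $(1+t^m)^{a_m}$ has exponent $m\,(a_m)_p$, where $(a_m)_p$ is the $p$-part of $a_m$. Since $\ld$ is $p$-class regular, these exponents are distinct for distinct parts $m$. Such an exponent is divisible by $d$ exactly when $m$ is. Let $a$ be the smallest one not divisible by $d$. Then $0<a<n$, and $\varphi=\pi_{(a,n-a)}$ satisfies $p\nmid\varphi(\ld)$.

The action of $\varphi$ factors $\Gamma$-equivariantly through the cohomology of a fibre of the summation map $M_a\times M_{n-a}\to A$. The subgroup $a\Gamma$ acts trivially there, because the loop $av$ lifts to the loop $v$ of translations of the first factor. Regard $\chi$ as a character of $\Gamma$. Since $d\nmid a$, some $\gamma\in a\Gamma$ has $\chi(\gamma)\neq1$. On $H^j(K_n;\Oc)_\chi$, this element acts as $\chi(\gamma)$ times an operator of $p$-power order, so $\gamma-1$ is invertible. But $\varphi(\gamma-1)=0$. Hence $\varphi U=0$.
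\end{pff}

\noindent{\em Proof of Theorem~\ref{main}(a),(b):}
We use induction on $n$, starting from the point $K_1$. By the universal coefficient theorem, Proposition~\ref{princ} gives the claims for the principal part, in degrees $j\leq2n-2n/p+1$ in case (b). If $n=p$, there is no other summand.

Let $\chi$ have order $d>1$, and put $r=n/d$. If $p\nmid n$, then $p\nmid r$, and Proposition~\ref{descent} applies in all degrees. If $p\mid n$, then $p\mid r$, and $j\leq2n-2n/p+1$ implies
\[
j-2n+2r\leq2r-2r/p+1 .
\]
So Proposition~\ref{descent} applies again. The upper bound in (b) follows from \eqref{duality}.\hfill$\Box$\medskip

\noindent{\em Proof of Theorem~\ref{restriction}:}
Let $j<2n-2n/\ell$, and let $p$ be any prime. The group $H^j(K_n;\Z_p)$ is torsion-free by what we have just proved. By Lemma~\ref{rational}, it equals its principal part, and so it is the dual of $H_j(K_n;\Z_p)^\circ$. Proposition~\ref{estimate} gives $j<g(\bar\F_n)$. By Lemma~\ref{comparison}, $H_j(K_n;\Z_p)^\circ$ is a direct summand of $H_j(M_n;\Z_p)$. So restriction is surjective at every prime.

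In degree $2n-2n/\ell$, Lemma~\ref{rational} provides classes that are not $A[n]$-invariant. These do not extend to $M_n$.\hfill$\Box$

\section{Sharpness}\label{sharp}

Let $n=pb$ with $b\geq2$, and put $N=2n-2b$. Let $\tau\in A[n]$ be the image of $n'v_3/n$. It has $p$-power order. By \eqref{duality}, the following proposition implies Theorem~\ref{main}(c).

\begin{prp}\label{torsion}
There is a class $[\mathcal Z]\in H_{N+1}(K_n;\Z)$ such that $\tau_*[\mathcal Z]-[\mathcal Z]$ has finite order divisible by $p$.
\end{prp}

We first construct the cycle. Let $Y\cong\mathbb P^{p-1}$ be the space of effective divisors of degree $p$ on $E$ with sum zero, viewed as subschemes of $E\times0$. Let $P_p$ be the punctual Hilbert scheme at the origin. Choose distinct points $t_0,\ldots,t_{b-1}$ with sum zero on the circle $\mathbb Rv_3/\Z v_3\subset E'$. Define $\mathcal Z:(\mathbb R/\Z)\times Y\times P_p^{b-1}\to K_n$ by
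\[
(s,D,\zeta_1,\ldots,\zeta_{b-1})\mapsto(D+t_0+sv_4)\sqcup(\zeta_1+t_1-sv_4)\sqcup\bigsqcup_{i\geq2}(\zeta_i+t_i).
\]
The pieces are disjoint, and the source has real dimension $1+b(2p-2)=N+1$.

To detect it, we use classes of $\F_n$, now regarded as cohomology classes of degree $N+1$. Drop the subscript $1$ from the generators of weight one, and write $w=w^{12}$. Put $\beta_i=z_p^{[b-1]}\beta_i'$, where
\begin{align*}
\beta_1'&=-(p-1)w^{p-2}w^{23}u^4,&\beta_3'&=w^{p-1}u^4,\\
\beta_2'&=(p-1)w^{p-2}u^3w^{14},&\beta_4'&=w^{p-1}u^3 .
\end{align*}
Superscripts on $u$ and $y$, and two-digit superscripts on $w$, are indices.

\begin{lem}\label{relation}
We have $\sum_i\theta_i\beta_i\in p\F_n$.
\end{lem}

\begin{pff}
By \eqref{theta}, $\theta_1w=\theta_2w=0$, and
\begin{align*}
\theta_3\beta_3'+\theta_4\beta_4'&=(p-1)w^{p-2}(y^{123}u^4+y^{124}u^3),\\
\theta_1(w^{23}u^4)&=y^{123}u^4+w^{23}w^{14},\\
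\theta_2(u^3w^{14})&=w^{23}w^{14}-y^{124}u^3 .
\end{align*}
Therefore $\sum_i\theta_i\beta_i'=0$. Moreover, $\theta_iz_p^{[b-1]}=p\,z_p^{[b-2]}u_p^i$, which lies in $p\F$ by Proposition~\ref{basis}.
\end{pff}

\begin{lem}\label{pairing}
We have $\la\beta_3,[\mathcal Z]\ra=\pm1$.
\end{lem}

\begin{pff}
Choose distinct nonzero points $c_1,\ldots,c_p\in E$ with sum zero. By \eqref{corr}, the class $p^{b-1}(b-1)!\,\beta_3$ is represented, up to sign, by the subschemes consisting of the following labelled pieces:
\begin{itemize}
\item a point on $c_i\times E'$, for each $i<p$;
\item a point on a fixed real $3$-torus on which the $v_4$-coordinate is constant;
\item $b-1$ punctual subschemes of length $p$, at arbitrary points.
\end{itemize}
Consider an intersection with $\mathcal Z$. The points on the $c_i\times E'$ must come from $D$, so $D=c_1+\cdots+c_p$. As $D$ is reduced, the punctual pieces are the translates of the $\zeta_i$, in one of $(b-1)!$ orders. The $3$-torus then contains the point over $c_p$, and this determines $s$.

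The $p+b-1$ points of support are distinct, so near the intersection $M_n$ is a product, with one factor for each point. The reduced points contribute a transversal intersection, of multiplicity $\pm1$. Each punctual piece contributes $(-1)^{p-1}p$ by \eqref{ES}. The motion of $\zeta_1$ with $s$ does not affect this, since the locus of punctual subschemes is translation invariant. All orders give the same sign. The total is $\pm p^{b-1}(b-1)!$.
\end{pff}

\noindent{\em Proof of Proposition~\ref{torsion}:}
A character of $A[n]$ that is nontrivial on $\tau$ has order $d$ divisible by $p$. Then either $d=p$, or $2n-2n/d\geq N+2$. In both cases it does not occur in $H_{N+1}(K_n;\C)$, by Lemma~\ref{rational}. So $\tau_*[\mathcal Z]-[\mathcal Z]$ has finite order.

Suppose that this order is prime to $p$. Then $\tau_*\mathcal Z-\mathcal Z$ bounds a chain in $K_n$ with coefficients in $\Z_{(p)}$. Sweep $\mathcal Z$ through $M_n$ by the translations $sn'v_3/n$, $0\leq s\leq1$, and close up with this chain. We obtain a cycle $\widetilde{\mathcal Z}$ of degree $N+2$. It lies over the circle $\mathbb Rv_3/\Z v_3$, and meets a general fibre over this circle in $n'$ translates of $\mathcal Z$. Hence, in $H_*(M_n;\Z_{(p)})$,
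\[
\theta_3[\widetilde{\mathcal Z}]=\pm n'[\mathcal Z],\qquad\theta_i[\widetilde{\mathcal Z}]=0\quad(i\neq3).
\]
By Lemma~\ref{pairing},
\[
\Big\la\sum_i\theta_i\beta_i,[\widetilde{\mathcal Z}]\Big\ra=\pm n'\la\beta_3,[\mathcal Z]\ra=\pm n' .
\]
The left side is divisible by $p$, by Lemma~\ref{relation}, while $n'$ is not. This contradiction completes the proof.\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{be} A. Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983), 755--782.

\bibitem{bh} C. Bessenrodt and D. Hill, \emph{Cartan invariants of symmetric groups and Iwahori-Hecke algebras}, arXiv:0809.4457.

\bibitem{bm} T. Braden and C. Mautner, \emph{Perverse sheaves on symmetric products of the plane}, arXiv:2208.14351.

\bibitem{br} J. Brian\c{c}on, \emph{Description de $\mathrm{Hilb}^n\C\{x,y\}$}, Invent. Math. 41 (1977), 45--89.

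\bibitem{bk} J. Brundan and A. Kleshchev, \emph{Cartan determinants and Shapovalov forms}, arXiv:math/0111306.

\bibitem{cg} N. Chriss and V. Ginzburg, \emph{Representation Theory and Complex Geometry}, Birkh\"auser, 1997.

\bibitem{dm} M. A. de Cataldo and L. Migliorini, \emph{The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002), 759--772.

\bibitem{es} G. Ellingsrud and S. A. Str\o mme, \emph{An intersection number for the punctual Hilbert scheme of a surface}, Trans. Amer. Math. Soc. 350 (1998), 2547--2552.

\bibitem{fhl} L. Fu, X. Huang and Z. Li, \emph{Supersingular Tate conjecture for irreducible symplectic varieties of known types: I}, arXiv:2609.38801.

\bibitem{gs} L. G\"ottsche and W. Soergel, \emph{Perverse sheaves and the cohomology of Hilbert schemes of smooth algebraic surfaces}, Math. Ann. 296 (1993), 235--245.

\bibitem{gr} I. Grojnowski, \emph{Instantons and affine algebras I: the Hilbert scheme and vertex operators}, Math. Res. Lett. 3 (1996), 275--291.

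\bibitem{hv} M. Hartlieb and M. Verni, \emph{On the topological Brauer group of generalized Kummer varieties}, arXiv:2512.14262.

\bibitem{hi} D. Hill, \emph{Elementary divisors of the Shapovalov form on the basic representation of Kac-Moody algebras}, arXiv:math/0610376.

\bibitem{jmw} D. Juteau, C. Mautner and G. Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. 27 (2014), 1169--1212.

\bibitem{km} S. Kapfer and G. Menet, \emph{Integral cohomology of the generalized Kummer fourfold}, Algebr. Geom. 5 (2018), 523--567; erratum, arXiv:1907.07031.

\bibitem{ma} E. Markman, \emph{Integral generators for the cohomology ring of moduli spaces of sheaves over Poisson surfaces}, Adv. Math. 208 (2007), 622--646.

\bibitem{na} H. Nakajima, \emph{Lectures on Hilbert Schemes of Points on Surfaces}, University Lecture Series 18, Amer. Math. Soc., 1999.

\bibitem{qw} Z. Qin and W. Wang, \emph{Integral operators and integral cohomology classes of Hilbert schemes}, Math. Ann. 331 (2005), 669--692; arXiv:math/0405600.

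\bibitem{to} B. Totaro, \emph{The integral cohomology of the Hilbert scheme of points on a surface}, Forum Math. Sigma 8 (2020), e40.

\bibitem{z} H. Zou, \emph{Quasi-$F$-split primitive symplectic varieties in positive characteristic}, arXiv:2609.35467.

\end{thebibliography}

\end{document}
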